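\documentclass[11pt,fleqn]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[boxed]{algorithm}
\usepackage[noend]{algorithmic}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Explicit Euclidean Sections of $\ell_1$,\\ or How to Get Constant Distortion in Dimension $n\log^{\gamma} n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
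Stable sparse recovery with a Euclidean error bound rests on subspaces $Y\subseteq\R^m$ on which the $\ell_1$ and $\ell_2$ norms are comparable, that is,
\begin{equation}\label{eq:section}
 \forall y\in Y,\qquad \norm{y}_1\le\sqrt m\,\norm{y}_2\le\Delta\,\norm{y}_1 .
\end{equation}
A random subspace of dimension $n$ has constant distortion $\Delta$ already for $m=O(n)$, and matching this deterministically is a long-standing problem. The best known explicit construction with constant distortion, due to Indyk (2007), has $m=n\,2^{(\log\log n)^{O(1)}}$.

For every fixed $\gamma\in(0,1]$, we construct in deterministic polynomial time a subspace of dimension $n$ that satisfies \eqref{eq:section} with $m\le n(\log n)^{\gamma}$ and $\Delta=O(1/\sqrt\gamma)$. The resulting embedding of $\ell_2^n$ into $\ell_1^m$ can be applied with $n^{1+o(1)}$ arithmetic operations. As a consequence, we obtain explicit codes over the reals, of rate $(\log n)^{-\gamma}$, for which linear programming corrects a constant fraction of arbitrary errors with the $\ell_2/\ell_1$ guarantee.
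\end{abstract}

\section{Introduction}

A \emph{sparse recovery} scheme observes a signal $e\in\R^m$ through a sensing matrix $S$, and must estimate $e$ from $Se$. The scheme is \emph{stable} if its error is controlled by the distance from $e$ to the $k$-sparse vectors. The classical results of Cand\`es, Romberg and Tao~\cite{CRT06} and of Donoho~\cite{D06} give a single matrix $S$ such that for every $e$, the vector $e'$ of least $\ell_1$ norm with $Se'=Se$ satisfies the \emph{$\ell_2/\ell_1$ guarantee}
\begin{equation}\label{eq:l2l1}
 \norm{e-e'}_2\le\frac{C}{\sqrt k}\,\min_{k\text{-sparse }e^*}\norm{e-e^*}_1 .
\end{equation}
These matrices are drawn at random. Producing comparable ones deterministically has been a central problem of the area from its start.

\paragraph{Explicit Schemes and Euclidean Sections.}
Whether \eqref{eq:l2l1} holds depends only on the kernel of $S$, through the following quantity.

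\begin{definition}
The \emph{distortion} of a subspace $Y\subseteq\R^m$ is
\[
 \Delta(Y):=\max_{0\ne y\in Y}\frac{\sqrt m\,\norm{y}_2}{\norm{y}_1}.
\]
A family of subspaces is \emph{explicit} if a deterministic algorithm outputs a basis in time polynomial in $m$.
\end{definition}

Up to constant factors, \eqref{eq:l2l1} is equivalent to $\Delta(\ker S)\le\sqrt{m/k}$, see~\cite{KT07}. Constant distortion is thus exactly what is needed to handle $k=\Omega(m)$. It also yields an embedding of Euclidean space into $\ell_1$ that preserves all distances up to a constant factor. Kashin~\cite{K77} and Figiel, Lindenstrauss and Milman~\cite{FLM77} proved that random subspaces of dimension $\Omega(m)$ have constant distortion. For the problem of finding explicit ones, see \cite{JS01,S06,GLR10}.

\paragraph{Average Sparsity and Overlapping Batches.}
Our starting point is the batch model of Andoni, Kamma, Krauthgamer and Price~\cite{AKKP18}. There the signal is cut into blocks that are sparse on average, and each measurement sees one block. They show that non-adaptive measurements gain essentially nothing from average sparsity, since any block may be the crowded one. Their scheme finds the crowded blocks using randomness and adaptivity.

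A fixed matrix has neither resource, but it can use several partitions into blocks, so that a typical entry is uncrowded in most of them. The useful block size depends on the sparsity, and about $\log\log m$ different sizes are needed. The difficulty is to keep the losses at these scales from accumulating. A similar issue arises in~\cite{AKKP18}, where a constant approximation is obtained by charging different scales to different columns. We will charge different scales to nearly orthogonal vectors.

\subsection{Main Result}

We show that constant distortion can be attained explicitly with a redundancy $m/n$ that is an arbitrarily small power of $\log n$.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that the following holds for every $\gamma\in(0,1]$ and every $n\ge n_0(\gamma)$. A deterministic algorithm, running in time polynomial in $n$, outputs a matrix $E\in\R^{m\times n}$ with $m\le n(\log n)^\gamma$, such that for all $x\in\R^n$,
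\[
 \norm{x}_2\le\norm{Ex}_2\le 8\norm{x}_2
 \qquad\text{and}\qquad
 \sqrt m\,\norm{Ex}_2\le\frac{C}{\sqrt\gamma}\,\norm{Ex}_1 .
\]
After this preprocessing, $Ex$ can be computed with $n^{1+o(1)}$ arithmetic operations.
\end{theorem}

To our knowledge, no explicit construction with constant distortion and $m\le n(\log n)^{O(1)}$ was known. The theorem stops short of $m=O(n)$, and its distortion is a large constant rather than $1+\eps$.

\paragraph{Stable Error Correction.}
Cand\`es and Tao~\cite{CT05} cast sparse recovery as error correction over the reals. A message $x$ is sent as $Ex$ and received as $Ex+e$, where $e$ has a few arbitrarily large entries and some noise in the others. In Section~\ref{sec:decode} we derive the following by the standard argument.

\begin{corollary}\label{cor:decode}
Let $E$ be as in Theorem~\ref{th:main}. There is $k=\Omega(\gamma m)$ such that for all $x\in\R^n$ and $e\in\R^m$, every minimizer $x'$ of $\norm{(Ex+e)-Ex'}_1$ satisfies
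\[
 \norm{x-x'}_2\le\frac1{\sqrt k}\,\min_{k\text{-sparse }e^*}\norm{e-e^*}_1 .
\]
\end{corollary}

\subsection{Related Work}

\paragraph{Explicit Sections.}
Constructions that go back to Rudin~\cite{R60} give constant distortion with $m=O(n^2)$. The closest earlier result is that of Indyk~\cite{I07}, who combined extractors with uncertainty principles and obtained $m=n\,2^{(\log\log n)^{O(1)}}$, with distortion $1+o(1)$. Guruswami, Lee and Razborov~\cite{GLR10} obtained $m=(1+o(1))n$ with distortion $(\log n)^{O(\log\log\log n)}$. Constant distortion with $m=O(n)$ is attainable using $n^{\delta}$ random bits, for every fixed $\delta>0$ \cite{GLW08,IS10}.

We borrow the doubly exponential sequence of block sizes from \cite{I07,GLR10}, and the use of local constraints on several partitions from \cite{GLR10,GLW08}. Tensor products were used for this problem by Indyk and Szarek~\cite{IS10}, and there the distortions of the factors multiply. Our main new ingredient is to take the tensor product separately at each frequency of a Fourier transform. The scales then commute, and the distortion does not grow with their number.

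\paragraph{Explicit Sensing Matrices.}
Lossless expanders yield the $\ell_1/\ell_1$ guarantee~\cite{BGIKS08}, which does not imply \eqref{eq:l2l1}. The restricted isometry property does imply it. Explicit matrices with this property first passed sparsity $(\text{number of rows})^{1/2}$ in~\cite{BDFKK11}, see also~\cite{FKS22}, and K\"ummerle and Mixon~\cite{KM26} recently reached the exponent $2/3-o(1)$. These results concern polynomially sparse signals, whereas we allow a constant fraction of nonzero entries.

\section{Preliminaries}

Logarithms are to base $2$. Let $G=\F_2^h$ and $N=2^h$. The \emph{density} of $T\subseteq G$ is $|T|/N$. For a Euclidean space $\cF$ with norm $|\cdot|$, let $\ell_2(G;\cF)$ be the space of functions $z:G\to\cF$. We write $\norm{z}_p:=(\sum_v|z(v)|^p)^{1/p}$, and denote by $z_T$ the function that equals $z$ on $T$ and vanishes elsewhere. The norm of a matrix or an operator is its spectral norm.

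The characters of $G$ are $\chi_\xi(v)=(-1)^{\xi\cdot v}$ for $\xi\in\F_2^h$. The \emph{multiplier} with \emph{symbol} $\xi\mapsto A(\xi)$, where each $A(\xi)$ is a linear map on $\cF$, sends $\chi_\xi\otimes u$ to $\chi_\xi\otimes A(\xi)u$. Its norm is $\max_\xi\norm{A(\xi)}$, and it is the convolution with $v\mapsto N^{-1}\sum_\xi A(\xi)\chi_\xi(v)$. Suppose $A(\xi)$ depends only on the restriction of $\chi_\xi$ to a subspace $W$. Then the multiplier acts on each coset of $W$ separately, as the multiplier on $W$ with the same symbol.

We use the strong extractor of Raz, Reingold and Vadhan, which is linear for each fixed seed (see also~\cite{CDS12}).

\begin{theorem}[\cite{RRV02}]\label{th:rrv}
For every $h$ and $\eps\in(0,1/2)$ there is an integer $r=O(\log^3(h/\eps))$ with the following property. For every integer $\kappa\in[r,h]$ there are explicit linear maps $\varphi_1,\ldots,\varphi_{2^r}:\F_2^h\to\F_2^{\kappa-r}$ such that for every distribution $\mu$ on $\F_2^h$ with $\max_v\mu(v)\le2^{-\kappa}$, the total variation distance between $\varphi_a(\mu)$ and the uniform distribution, averaged over $a$, is at most $\eps$.
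\end{theorem}

One may increase $r$ by repeating maps and dropping output bits. From now on we fix
\[
 \eps:=h^{-2},\qquad t:=2^r,\qquad\text{with }\ h\le t\le2^{O(\log^3h)} .
\]

\begin{corollary}\label{cor:sample}
For every power of two $d\in[t,N]$ there are explicit subspaces $W_1,\ldots,W_t\subseteq G$, each of size $d$, with the following property. Let $p:G\to[0,\frac{d}{tN}]$ have total mass at most $1$, and for each $a$ let $B_a$ be a union of cosets of $W_a$ of density at most $2\eps$. Then $\frac1t\sum_ap(B_a)\le5\eps$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:rrv} with $2^{-\kappa}=d/(tN)$. Taking $\mu$ uniform shows that at most a $2\eps$ fraction of the maps are not onto. Replace these by arbitrary linear maps that are onto, which raises the error to at most $3\eps$, and let $W_a=\ker\varphi_a$. Since $d\ge t$, there is a distribution $\mu\ge p$ with $\max_v\mu(v)\le d/(tN)$. It satisfies $\frac1t\sum_a\mu(B_a)\le2\eps+3\eps$.
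\end{proof}

Indyk's embedding will be applied only to blocks of dimension $2^{(\log\log n)^{O(1)}}$, where its redundancy is $(\log n)^{o(1)}$.

\begin{theorem}[\cite{I07}]\label{th:indyk}
For every large $b$, one can compute deterministically, in time polynomial in $b$, a matrix $J\in\R^{b'\times b}$ with $b'\le b\,2^{(\log\log b)^{O(1)}}$, such that $\norm{z}_2\le\norm{Jz}_2\le2\norm{z}_2$ and $\norm{Jz}_1\ge\frac12\sqrt{b'}\,\norm{z}_2$ for all $z\in\R^b$.
\end{theorem}

The last tool is a fixed power of the Margulis--Gabber--Galil graph.

\begin{theorem}[\cite{GG81}, see {\cite[Section~8]{HLW06}}]\label{th:expander}
There is a constant $R$ such that for every perfect square $M$, there is an explicit $R$-regular multigraph on $M$ vertices whose random walk matrix has all nontrivial eigenvalues in $[-\frac1{32},\frac1{32}]$.
\end{theorem}

\section{Spreading a Constant Fraction of the Mass}\label{sec:weak}

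We first prove a weaker statement, in which a constant fraction of the mass of every vector is spread over a set of density $2^{-O(\log^3h)}$. Section~\ref{sec:main} raises this density to a constant.

Fix a constant $\eta\le1/2$ such that $1/\eta$ is a power of two, and let $f:=t/\eta$. Throughout, $h$ is sufficiently large in terms of $\eta$, and the constants in $O(\cdot)$ are absolute.

\begin{theorem}\label{th:weak}
There are an absolute constant $c>0$ and an integer $L\le150\log h$ for which the following holds. For every integer $j\ge1$, with $\cF=(\R^f)^{\otimes L}\otimes\R^j$, there is an explicit subspace $X\subseteq\ell_2(G;\cF)$ of dimension at least $(1-\eta)^LN\dim\cF$, such that every unit vector $x\in X$ has a restriction $x'=x_T$ with
\[
 \norm{x'}_2\ge c\sqrt\eta\qquad\text{and}\qquad\norm{x'}_\infty^2\le f^{2000}/N .
\]
\end{theorem}

\subsection{High Level Description}

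The subspace $X$ is defined by $L$ families of constraints. The $\ell$th family is local to cosets of size $d_\ell$, and removes at most an $\eta$ fraction of the dimension.

Given a unit vector $x\in X$, we split its large entries into pieces $y_1,\ldots,y_L$, where $y_\ell$ has somewhat more than $N/d_\ell$ entries. Let $x'$ be the remainder, and suppose it has at most half of the mass. A typical coset of size $d_\ell$ contains few entries of $y_\ell$. This lets us form a combination $w_\ell$ of the constraints that equals $\eta y_\ell$ plus a function with almost no mass on small sets, and has norm $O(\sqrt\eta\,\norm{y_\ell}_2)$. The sum $w=\sum_\ell w_\ell$ is orthogonal to $x$, yet its inner product with $\sum_\ell y_\ell$ is $\Omega(\eta)$. Hence $\norm{x'}_2\ge\Omega(\eta)/\norm{w}_2$.

The triangle inequality gives only $\norm{w}_2=O(\sqrt{\eta L})$. To remove the factor $L$ we show that $w_\ell$ and $w_{\ell'}$ are nearly orthogonal when $d_{\ell'}$ is much smaller than $d_\ell$. This is where commutation is used. The operator that creates $w_{\ell'}$ can be moved past the one that creates $w_\ell$, and applied directly to $y_\ell$. Being local, it hardly changes the scale of $y_\ell$.

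\subsection{Two Derandomization Lemmas}

The first lemma provides multipliers that flatten every sufficiently sparse function. It is a fourth moment argument in the tradition of~\cite{R60}.

\begin{lemma}\label{l:label}
Let $d=2^\nu\ge f$. In time polynomial in $d$ one can find $\lambda:\F_2^\nu\to\F_2^{\log f}$ with the following property. For $0\ne u\in\F_2^{\log f}$, let $M_u$ be the multiplier on $\F_2^\nu$ with scalar symbol $(-1)^{u\cdot\lambda(\xi)}$. Then for every Euclidean space $\cF$ and every $z:\F_2^\nu\to\cF$ with $|\supp z|\le d^{1/8}$,
\[
 \norm{M_uz}_4\le O(d^{-1/4})\,\norm{z}_2 .
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be a uniformly random polynomial of degree less than $96$ over $\F_d$, followed by the projection to $\log f$ bits. Fix $u\ne0$. The signs $\theta(\xi)=(-1)^{u\cdot\lambda(\xi)}$ are uniform and $96$-wise independent. Let $K$ be the convolution kernel of $M_u$. For $b=(b_1,\ldots,b_4)\in(\F_2^\nu)^4$, set
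\[
 \Gamma(b):=\sum_v\prod_{i=1}^4K(v+b_i)
 =d^{-3}\sum_{\xi_1+\xi_2+\xi_3+\xi_4=0}\ \prod_{i=1}^4\theta(\xi_i)\chi_{\xi_i}(b_i).
\]
In the last sum, if two of the $\xi_i$ coincide then so do the other two. By inclusion--exclusion, such terms add up to $d^2\pi(b)+O(d)$. Here $\pi(b)$ counts the ways to split $\{1,2,3,4\}$ into two pairs so that $b$ is constant on each pair.

The other terms add up to a multilinear polynomial $Z$ of degree $4$ in the signs. It has at most $d^3/24$ monomials, with coefficients at most $24$ in absolute value, so $\E Z^2\le24d^3$. The $24$th moment of $Z$ is the same as for fully independent signs. The hypercontractive inequality \cite[Theorem~9.21]{O14} therefore gives $(\E Z^{24})^{1/24}\le23^2(\E Z^2)^{1/2}\le2600\,d^{3/2}$, and hence
\[
 \Pr\big[\,|Z|>2600\,d^{7/4}\,\big]\le d^{-6}.
\]
There are fewer than $d^5$ pairs $(u,b)$. By trying all $d^{96}$ polynomials, we find one for which $|Z|\le2600\,d^{7/4}$ for every pair. Then $|\Gamma(b)|\le\pi(b)/d+O(d^{-5/4})$, and
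\[
 \norm{M_uz}_4^4=\sum_b\Gamma(b)\ip{z(b_1)}{z(b_2)}\ip{z(b_3)}{z(b_4)}
 \le\frac3d\norm{z}_2^4+O(d^{-5/4})\norm{z}_1^4 .
\]
Finally, $\norm{z}_1^4\le|\supp z|^2\norm{z}_2^4\le d^{1/4}\norm{z}_2^4$.
\end{proof}

The second lemma will keep the constraints well conditioned at all frequencies at once. Logarithmic losses are unaffordable here, and a net of the sphere is too large to enumerate. We use instead high moments of a few quadratic forms, in the spirit of Barvinok~\cite{B93}. The symbol $\circ$ denotes the entrywise product.

\begin{lemma}\label{l:signs}
Let $t\le f$ and $N\le2^f$. Given $\Sigma_1,\ldots,\Sigma_N\in\{\pm1\}^{t\times f}$, one can find deterministically, in time polynomial in $N$ and $f$, a matrix $\sigma\in\{\pm1\}^{t\times f}$ such that $\norm{\sigma\circ\Sigma_i}^2\le49f$ for all $i$.
\end{lemma}

\begin{proof}
We fix the entries of $\sigma$ one at a time, row by row, and treat the unfixed entries as independent standard Gaussians. Let $\zeta\in\R^f$ be another standard Gaussian vector, and consider the potential
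\[
 \Phi:=\sum_{i=1}^N\E\,\norm{(\sigma\circ\Sigma_i)\zeta}_2^{2f}.
\]
Initially, $\norm{(\sigma\circ\Sigma_i)\zeta}_2^2$ is a product of two independent chi-squared variables with $f$ and $t$ degrees of freedom. Each has $f$th moment at most $(3f)^f$, so $\Phi\le N(3f)^{2f}\le(18f^2)^f$.

As a function of a single entry $\tau$ of $\sigma$, each integrand has the form $(A+(B+B'\tau)^2)^f$ with $A\ge0$. The even powers of $\tau$ in this polynomial have nonnegative coefficients. So replacing a Gaussian $\tau$ by a uniform sign does not increase $\Phi$, and neither does fixing $\tau$ to the better of the two signs. When all entries are fixed, projecting $\zeta$ on a top singular vector gives
\[
 (18f^2)^f\ge\Phi\ge\norm{\sigma\circ\Sigma_i}^{2f}\,(2f-1)!!\ge\norm{\sigma\circ\Sigma_i}^{2f}(f/\mathrm e)^f .
\]
This implies the bound, because $18\mathrm e<49$.

It remains to compute $\Phi$. Suppose the first $a-1$ rows and the first $u$ entries of row $a$ are fixed. Conditioned on $\zeta$, the variable $\norm{(\sigma\circ\Sigma_i)\zeta}_2^2$ is distributed as
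\[
 Q_1+\big(\sqrt{Q_2}+\sqrt{Q_3}\,\omega_0\big)^2+Q_4\,(\omega_1^2+\cdots+\omega_{t-a}^2),
\]
where the $\omega$'s are independent standard Gaussians, and $Q_1,\ldots,Q_4$ are quadratic forms in $\zeta$ with integer matrices. Namely, $Q_1$ comes from the fixed rows, $Q_2$ is the square of the fixed part of row $a$ applied to $\zeta$, $Q_3=\sum_{u'>u}\zeta_{u'}^2$, and $Q_4=\norm{\zeta}_2^2$. Averaging the $f$th power over the $\omega$'s gives an explicit polynomial of degree $f$ in $Q_1,\ldots,Q_4$. The mixed moments of these four forms can be read off from the power series
\[
 \E\exp\Big(\sum_{l=1}^4s_lQ_l(\zeta)\Big)=\det\Big(I-2\sum_ls_lQ_l\Big)^{-1/2}
 =\exp\Big(\sum_{q\ge1}\frac1{2q}\tr\Big(2\sum_ls_lQ_l\Big)^q\Big).
\]
This series has four variables, so its terms up to degree $f$ can be computed exactly in time polynomial in $f$.
\end{proof}

\subsection{The Construction}

Let $d_1=N$ and $\log d_{\ell+1}=\lceil0.99\log d_\ell\rceil$, and let $L$ be the first index with $d_L\le f^{2000}$. Then
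\begin{equation}\label{eq:scales}
 d_\ell^{0.99}\le d_{\ell+1}\le d_\ell^{0.995},\qquad f^{1980}\le d_L\le f^{2000},\qquad L\le150\log h .
\end{equation}
We index the coordinates of $\R^f$ by $u\in\F_2^{\log f}$. For a subspace $W\subseteq G$ with a fixed basis $b_1,\ldots,b_\nu$, write $\xi|_W:=(\xi\cdot b_1,\ldots,\xi\cdot b_\nu)$. The subspace $X$ is defined by Algorithm~\ref{alg:weak}.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\FOR{$\ell=1$ \TO $L$}
\STATE let $W_{\ell,1},\ldots,W_{\ell,t}$ be subspaces of size $d_\ell$ \COMMENT{by Corollary~\ref{cor:sample}}
\STATE let $\lambda_\ell$ be the labeling for $d=d_\ell$ \COMMENT{by Lemma~\ref{l:label}}
\STATE for each $\xi\in\F_2^h$, let $\Sigma_\xi(a,u)\leftarrow(-1)^{u\cdot\lambda_\ell(\xi|_{W_{\ell,a}})}$
\STATE find $\sigma$ with $\norm{\sigma\circ\Sigma_\xi}^2\le49f$ for all $\xi$ \COMMENT{by Lemma~\ref{l:signs}}
\STATE let $\psi_{\ell,a}(\xi)\in\R^f$ be the $a$th row of $f^{-1/2}(\sigma\circ\Sigma_\xi)$
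\STATE let $K_\ell(\xi)\leftarrow\{\psi_{\ell,1}(\xi),\ldots,\psi_{\ell,t}(\xi)\}^\perp\subseteq\R^f$
\ENDFOR
\RETURN $X=\bigoplus_{\xi}\ \chi_\xi\otimes K_1(\xi)\otimes\cdots\otimes K_L(\xi)\otimes\R^j$
\end{algorithmic}
\caption{Constructing the Subspace}
\label{alg:weak}
\end{algorithm}

The running time is polynomial in $N\dim\cF$. Every $K_\ell(\xi)$ has dimension at least $f-t=(1-\eta)f$, which gives the dimension bound of Theorem~\ref{th:weak}.

Let $P_{\ell,a}$ be the multiplier whose symbol acts as $\psi_{\ell,a}(\xi)\psi_{\ell,a}(\xi)^\top$ on the $\ell$th tensor factor of $\cF$, and as the identity on the other factors. It is an orthogonal projection, it vanishes on $X$, and it acts on each coset of $W_{\ell,a}$ separately. Let $H_\ell:=\sum_aP_{\ell,a}$.

\begin{claim}\label{c:basic}
The following hold for all $\ell,\ell'\in[L]$.
\begin{enumerate}
\item $H_\ell H_{\ell'}=H_{\ell'}H_\ell$ and $\norm{H_\ell}\le49$.
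\item For all $z_1,\ldots,z_t$, we have $\norm{\sum_aP_{\ell,a}z_a}_2^2\le49\sum_a\norm{P_{\ell,a}z_a}_2^2$.
\item If $z$ is supported on at most $d_\ell^{1/8}$ points of a single coset of $W_{\ell,a}$, then
\[
 \norm{(P_{\ell,a}-\tfrac1fI)z}_4\le O(d_\ell^{-1/4})\norm{z}_2
 \qquad\text{and}\qquad
 \norm{P_{\ell,a}z}_2^2\le\tfrac2f\norm{z}_2^2 .
\]
\end{enumerate}
\end{claim}

\begin{proof}
The symbols of distinct scales act on distinct tensor factors, so they commute. On its own factor, the symbol of $H_\ell$ is $f^{-1}(\sigma\circ\Sigma_\xi)^\top(\sigma\circ\Sigma_\xi)$, whose norm is at most $49$. This proves the first item.

For the second, let $y$ be a unit vector. By Cauchy--Schwarz,
\[
 \Big\langle y,\sum_aP_{\ell,a}z_a\Big\rangle=\sum_a\ip{P_{\ell,a}y}{P_{\ell,a}z_a}
 \le\ip{y}{H_\ell y}^{1/2}\Big(\sum_a\norm{P_{\ell,a}z_a}_2^2\Big)^{1/2}.
\]

For the third, the $(u',u'+u)$ entry of $\psi_{\ell,a}(\xi)\psi_{\ell,a}(\xi)^\top$ is
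$f^{-1}\sigma(a,u')\sigma(a,u'+u)(-1)^{u\cdot\lambda_\ell(\xi|_{W_{\ell,a}})}$.
So on each coset,
\[
 P_{\ell,a}=\tfrac1fI+\tfrac1f\sum_{u\ne0}M_uU_u ,
\]
where $U_u$ is a signed permutation of the coordinates of $\cF$, applied pointwise. The $\ell_4$ bound follows from Lemma~\ref{l:label} and the triangle inequality. Moreover, $\norm{z}_{4/3}\le d_\ell^{1/32}\norm{z}_2$, so H\"older's inequality gives
\[
 \norm{P_{\ell,a}z}_2^2=\ip{z}{P_{\ell,a}z}\le\big(\tfrac1f+O(d_\ell^{-7/32})\big)\norm{z}_2^2 .
\]
By \eqref{eq:scales}, this is at most $\frac2f\norm{z}_2^2$.
\end{proof}

\subsection{Controlling a Single Scale}

Call $z\in\ell_2(G;\cF)$ \emph{$\ell$-admissible} if
\[
 \norm{z}_2\le1,\qquad|\supp z|\le Nd_\ell^{-0.9},\qquad\text{and, if $\ell>1$, also }\ \norm{z}_\infty^2\le\frac{d_\ell}{tN}.
\]
Call a set \emph{thin} if its density is at most $f^{-40}$, and let $\norm{g}_*:=\max\{\norm{g_T}_2:T\text{ is thin}\}$.

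\begin{lemma}\label{l:scale}
For every $\ell$-admissible $z$ there are functions $w,g,s$ with $w\perp X$ and
\[
 w=\eta z+g=H_\ell z-s ,
\]
that satisfy the following.
\begin{enumerate}
\item $\norm{w}_2^2\le98\eta\norm{z}_2^2$.
\item $\norm{s}_2=O(1)$ and $\norm{s}_\infty\le t\sqrt{d_\ell}\,\norm{z}_\infty$. The support of $s$ has density at most $t\,d_\ell^{-0.025}$, and in particular it is thin.
\item $\norm{g}_*=O(1/h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index $\ell$. Call a coset of $W_a$ \emph{crowded} if it contains more than $d^{1/8}$ points of $\supp z$. For each $a$, the union of the crowded cosets has density at most $d\cdot d^{-0.9}/d^{1/8}=d^{-0.025}$. Let $z_a$ be the restriction of $z$ to the uncrowded cosets of $W_a$, and define
\[
 w:=\sum_aP_az_a,\qquad s:=\sum_aP_a(z-z_a),\qquad g:=w-\eta z .
\]
Each $P_a$ is self-adjoint and vanishes on $X$, so $w\perp X$. By Claim~\ref{c:basic}, with its third item applied to each coset,
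\[
 \norm{w}_2^2\le49\cdot t\cdot\tfrac2f\norm{z}_2^2=98\eta\norm{z}_2^2 .
\]

Next, $\norm{s}_2\le\norm{Hz}_2+\norm{w}_2=O(1)$. The function $P_a(z-z_a)$ is supported on the crowded cosets of $W_a$, and its $\ell_2$ norm on each of them is at most $\sqrt d\,\norm{z}_\infty$. Summing over $a$ gives the second item, where thinness follows from $t\,d^{-0.025}\le f^{-48}$.

We turn to $g$. Call a coset of $W_a$ \emph{good} if it is uncrowded and the squared $\ell_2$ norm of $z$ on it is at most $d/(\eps N)$. Let $z'_a$ be the restriction of $z$ to the good cosets. The other cosets have total density at most $d^{-0.025}+\eps\le2\eps$. For $\ell>1$, Corollary~\ref{cor:sample} with $p(v)=|z(v)|^2$ gives
\begin{equation}\label{eq:lost}
 \frac1t\sum_a\norm{z-z'_a}_2^2\le5\eps .
\end{equation}
For $\ell=1$ the only coset is $G$ itself, and it is good, so \eqref{eq:lost} holds as well. Since $\eta=t/f$,
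\[
 g=\sum_a(P_a-\tfrac1fI)z'_a\ +\ \sum_aP_a(z_a-z'_a)\ -\ \frac1f\sum_a(z-z'_a).
\]
The function $z_a-z'_a$ lives on uncrowded cosets. Hence, by Claim~\ref{c:basic} and \eqref{eq:lost}, the second sum has squared $\ell_2$ norm at most $49\cdot\frac2f\cdot5\eps t=O(\eps)$. By \eqref{eq:lost} and Cauchy--Schwarz, the third has $\ell_2$ norm at most $\eta\sqrt{5\eps}$. Both norms are $O(1/h)$.

For the first sum, we add the $\ell_4$ bounds of Claim~\ref{c:basic} over the good cosets $B$ of $W_a$, and get
\[
 \norm{(P_a-\tfrac1fI)z'_a}_4^4\le O(1/d)\sum_B\norm{z_B}_2^4\le O\Big(\frac1{\eps N}\Big).
\]
So the first sum has $\ell_4$ norm $O(t\,(\eps N)^{-1/4})$. By H\"older's inequality, its $\ell_2$ norm on a thin set is $O(t\,\eps^{-1/4}f^{-10})$. This is $O(1/h)$, because $f\ge t\ge h$.
\end{proof}

\subsection{Controlling the Interaction Between Scales}

Fix a unit vector $x\in X$, and rank the points of $G$ by decreasing $|x(v)|$. Let $k_0:=0$ and $k_\ell:=\lfloor Nd_\ell^{-0.95}\rfloor$. Let $y_\ell$ be the restriction of $x$ to the ranks in $(k_{\ell-1},k_\ell]$, and set $y:=\sum_\ell y_\ell$ and $x':=x-y$. The support of $y$ is thin. The point of rank $i$ has $|x(v)|^2\le1/i$, so by \eqref{eq:scales},
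\begin{equation}\label{eq:pieces}
 |\supp y_\ell|\le Nd_\ell^{-0.95},\qquad
 \norm{y_\ell}_\infty^2\le\frac{d_\ell^{0.96}}N\ \text{ for }\ell>1,\qquad
 \norm{x'}_\infty^2\le\frac{f^{2000}}N .
\end{equation}
In particular, $y_\ell$ is $\ell$-admissible. Let $w_\ell,g_\ell,s_\ell$ be the functions that Lemma~\ref{l:scale} provides for it. The next lemma is the heart of the proof.

\begin{lemma}\label{l:orth}
If $\ell'\ge\ell+1100$, then $|\ip{w_\ell}{w_{\ell'}}|=O(1/h)$.
\end{lemma}

\begin{proof}
Write $d=d_\ell$ and $d'=d_{\ell'}$. By \eqref{eq:scales} we have $d'\le d^{0.005}$, and so $td'\le d^{0.01}$. Since $w_{\ell'}=H_{\ell'}y_{\ell'}-s_{\ell'}$,
\begin{equation}\label{eq:split}
 \ip{w_\ell}{w_{\ell'}}=\ip{H_{\ell'}w_\ell}{y_{\ell'}}-\ip{w_\ell}{s_{\ell'}} .
\end{equation}

Consider first the term $\ip{w_\ell}{s_{\ell'}}=\eta\ip{y_\ell}{s_{\ell'}}+\ip{g_\ell}{s_{\ell'}}$. Lemma~\ref{l:scale} and \eqref{eq:pieces} give $\norm{s_{\ell'}}_\infty\le td'/\sqrt N$, and hence
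\[
 |\ip{y_\ell}{s_{\ell'}}|\le|\supp y_\ell|^{1/2}\,\norm{s_{\ell'}}_\infty\le d^{-0.475}\,td'\le d^{-0.46}\le1/h .
\]
Also $|\ip{g_\ell}{s_{\ell'}}|\le\norm{g_\ell}_*\norm{s_{\ell'}}_2=O(1/h)$, because $s_{\ell'}$ has thin support.

For the other term of \eqref{eq:split}, let $U:=\bigcup_aW_{\ell',a}$, so that $|U|\le d^{0.01}$. For any function $\phi$, the value $(H_{\ell'}\phi)(v)$ depends only on the restriction of $\phi$ to $v+U$. Together with $\norm{H_{\ell'}}\le49$, this gives
\begin{equation}\label{eq:local}
 |\supp H_{\ell'}\phi|\le d^{0.01}|\supp\phi|
 \qquad\text{and}\qquad
 \norm{H_{\ell'}\phi}_\infty^2\le49^2d^{0.01}\norm{\phi}_\infty^2 .
\end{equation}
Let $z:=\frac1{49}H_{\ell'}y_\ell$. By \eqref{eq:pieces} and \eqref{eq:local}, its support has size at most $Nd^{-0.94}$, and if $\ell>1$ then $\norm{z}_\infty^2\le d^{0.97}/N\le d/(tN)$. Thus $z$ is $\ell$-admissible too, and Lemma~\ref{l:scale} decomposes $H_\ell z$ as $\eta z+g+s$. As $H_\ell$ and $H_{\ell'}$ commute,
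\[
 H_{\ell'}w_\ell=H_\ell H_{\ell'}y_\ell-H_{\ell'}s_\ell=49g+z',
 \qquad\text{where }\ z':=49(\eta z+s)-H_{\ell'}s_\ell .
\]
The support of $y_{\ell'}$ is thin, so $|\ip{g}{y_{\ell'}}|=O(1/h)$. By Lemma~\ref{l:scale} and \eqref{eq:local}, we have $\norm{z'}_2=O(1)$, and the support of $z'$ has density at most $3t\,d^{-0.015}$. Therefore
\[
 |\ip{z'}{y_{\ell'}}|\le\norm{z'}_2\,|\supp z'|^{1/2}\,\norm{y_{\ell'}}_\infty
 =O\big((td'\,d^{-0.015})^{1/2}\big)=O(d^{-0.0025}).
\]
Since $d\ge f^{1980}$, this is also $O(1/h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weak}]
In view of \eqref{eq:pieces}, it remains to bound $\norm{x'}_2$ from below. We may assume that $\norm{y}_2^2\ge1/2$, since otherwise $\norm{x'}_2^2\ge1/2$.

Let $w:=\sum_\ell w_\ell$. In the expansion of $\norm{w}_2^2$, bound the pairs with $|\ell-\ell'|<1100$ by $\frac12(\norm{w_\ell}_2^2+\norm{w_{\ell'}}_2^2)$, and the other pairs by Lemma~\ref{l:orth}. As $L=O(\log h)$ and $\sum_\ell\norm{y_\ell}_2^2\le1$,
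\[
 \norm{w}_2^2\le2200\sum_\ell\norm{w_\ell}_2^2+O(L^2/h)=O(\eta).
\]
On the other hand, the $y_\ell$ have disjoint supports and $y$ has thin support, so
\[
 \ip{w}{y}=\eta\norm{y}_2^2+\sum_\ell\ip{g_\ell}{y}\ge\frac\eta2-O(L/h)\ge\frac\eta4 .
\]
Finally, $w\perp X$ implies $\ip{w}{y}=-\ip{w}{x'}$. We conclude that $\norm{x'}_2\ge\eta/(4\norm{w}_2)\ge c\sqrt\eta$.
\end{proof}

\section{Constant Distortion}\label{sec:main}

We now prove Theorem~\ref{th:main}. We group the points of $G$ into small blocks so that the norms of the blocks are well spread, and then embed each block by Theorem~\ref{th:indyk}. The blocks come from the standard sampler based on expander walks.

\begin{lemma}\label{l:blocks}
Let $\Lambda\ge1$, $\beta\in(0,1]$ and $D:=\lceil\log(128\Lambda/\beta^2)\rceil$, and suppose $R^{D-1}\le N$. There are $D$ explicit partitions of $G$, each into $M$ possibly empty blocks of size at most $R^{D-1}$, with $MR^{D-1}\le4N$, such that the following holds. If $x'\in\ell_2(G;\cF)$ has $\norm{x'}_2\ge\beta$ and $\norm{x'}_\infty^2\le\Lambda/N$, then
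\[
 \sum_B\norm{x'_B}_2\ge\frac{\beta D\sqrt M}{23},
\]
where the sum ranges over all $DM$ blocks.
\end{lemma}

\begin{proof}
Let $M$ be the least perfect square with $MR^{D-1}\ge N$, so that $MR^{D-1}\le4N$. Identify $G$ with a set of walks with $D$ vertices in the graph of Theorem~\ref{th:expander}. The $i$th partition groups the walks by their $i$th vertex.

Let $\rho=\norm{x'}_2$, and call a block \emph{heavy} if $\norm{x'_B}_2^2>32\rho^2/M$. In each partition, at most $M/32$ blocks are heavy. Let $\Pi_i$ be the coordinate projection onto the vertices whose block in the $i$th partition is heavy, and let $A$ be the random walk matrix. Splitting off the trivial eigenvector gives $\norm{\Pi_{i'}A^{i'-i}\Pi_i}\le\frac1{32}+\frac1{32}$ for $i<i'$. So for $I\subseteq[D]$, a random walk is in a heavy block at all times in $I$ with probability at most $16^{1-|I|}$.

By a union bound over $I$, at most $4N\cdot2^D\cdot16^{1-D/2}=64N2^{-D}$ points lie in $D/2$ or more heavy blocks. On these points $x'$ has squared norm at most $64\Lambda2^{-D}\le\rho^2/2$. Thus the sum of $\norm{x'_B}_2^2$ over the blocks that are not heavy is at least $D\rho^2/4$. Each of these blocks has $\norm{x'_B}_2\le\rho\sqrt{32/M}$, so their norms add up to at least $\rho D\sqrt M/(4\sqrt{32})$.
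\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\eta\in(\gamma/1200,\gamma/600]$ be the inverse of a power of two, and let
\[
 h:=\lfloor\log n-(\log\log n)^5\rfloor,\qquad j:=\Big\lceil\frac{n}{N(f-t)^L}\Big\rceil .
\]
Since $f^L=2^{O(\log^4h)}$, we have $Nf^L\le n$, and so rounding increases $j$ by a factor of at most $2$. The subspace $X$ of Theorem~\ref{th:weak} has dimension at least $n$, and
\begin{equation}\label{eq:size}
 N\dim\cF\le2n(1-\eta)^{-L}\le2n\,h^{300\eta}\le2n(\log n)^{\gamma/2}.
\end{equation}
In particular, $\dim\cF=2^{O((\log\log n)^5)}$.

Compute an orthogonal basis of $X$ whose members have the form $\chi_\xi\otimes u$ and lengths in $[1,2]$, and keep $n$ of them. This defines $E_0:\R^n\to X$ with $\norm{\phi}_2\le\norm{E_0\phi}_2\le2\norm{\phi}_2$ for all $\phi\in\R^n$.

Apply Lemma~\ref{l:blocks} with $\Lambda=f^{2000}$ and $\beta=c\sqrt\eta$, so that $D=O((\log\log n)^3)$. After padding with zeros, the restriction of $x\in X$ to a block is a vector of dimension
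\[
 b:=R^{D-1}\dim\cF=2^{O((\log\log n)^5)}.
\]
Let $J\in\R^{b'\times b}$ be the matrix of Theorem~\ref{th:indyk}, and define $E_1x:=(Jx_B)_B$. By \eqref{eq:size}, the number of coordinates of $E_1x$ is
\[
 m=DMb'\le4D\cdot N\dim\cF\cdot2^{(\log\log\log n)^{O(1)}}\le n(\log n)^{\gamma/2+o(1)}\le n(\log n)^\gamma .
\]

Let $x\in X$ be a unit vector, and let $x'$ be its restriction from Theorem~\ref{th:weak}. Every point lies in exactly $D$ blocks, so $\sqrt D\le\norm{E_1x}_2\le2\sqrt D$. By Lemma~\ref{l:blocks},
\[
 \norm{E_1x}_1\ge\frac{\sqrt{b'}}2\sum_B\norm{x'_B}_2\ge\frac{\beta D\sqrt{Mb'}}{46}\ge\frac{\beta}{92}\sqrt m\,\norm{E_1x}_2 .
\]
Let $E$ be $E_1E_0$ multiplied by a power of two in $[D^{-1/2},2D^{-1/2}]$. It satisfies both norm bounds of the theorem, since $92/\beta=O(1/\sqrt\gamma)$.

All the steps take time polynomial in $n$. To apply $E$, we multiply by a matrix of order at most $\dim\cF$ at each frequency, perform $\dim\cF$ Walsh--Hadamard transforms of length $N$, and apply $J$ to each block. Since $b=n^{o(1)}$, this takes $n^{1+o(1)}$ operations.
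\end{proof}

\section{Stable Recovery from a Constant Fraction of Errors}\label{sec:decode}

For completeness, we include the standard passage from distortion to recovery, see e.g.~\cite{KT07}.

\begin{proof}[Proof of Corollary~\ref{cor:decode}]
Let $\Delta=C/\sqrt\gamma$ and $k=\lfloor m/(16\Delta^2)\rfloor$. Let $T$ index the $k$ largest entries of $e$ in absolute value, and let $\omega=\norm{e_{T^c}}_1$. Set $v=E(x-x')$. By Theorem~\ref{th:main},
\[
 \norm{v_T}_1\le\sqrt k\,\norm{v}_2\le\Delta\sqrt{k/m}\,\norm{v}_1\le\tfrac14\norm{v}_1 .
\]
Since $x'$ is a minimizer,
\[
 \norm{e_T}_1+\omega\ge\norm{e+v}_1\ge\norm{e_T}_1-\norm{v_T}_1+\norm{v_{T^c}}_1-\omega .
\]
Hence $\frac12\norm{v}_1\le\norm{v_{T^c}}_1-\norm{v_T}_1\le2\omega$, and
\[
 \norm{x-x'}_2\le\norm{v}_2\le4\Delta\omega/\sqrt m\le\omega/\sqrt k .\qedhere
\]
\end{proof}

The same computation shows that every matrix $S$ whose kernel is the range of $E$ satisfies \eqref{eq:l2l1} for this $k$.

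\section{Future Directions}

The main problem that remains is constant distortion with $m=O(n)$. In our construction each of the $\Theta(\log\log n)$ scales costs a factor of $1-\eta$ in the rate, while our bound on the distortion is $O(\eta^{-1/2})$. So no choice of $\eta$ makes both bounds constant. It seems that one would need a single family of constraints that can be analyzed across an unbounded number of scales.

A second problem is distortion $1+\eps$ with $m=n(\log n)^{O(1)}$. Our argument shows that some constant fraction of the mass is spread, and this would have to be improved to almost all of the mass.

Finally, Lemmas~\ref{l:label} and~\ref{l:signs} find their objects by a search, whose running time is a polynomial of high degree. Algebraic replacements for them would make the construction much simpler to describe and to compute.

\end{document}
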